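\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{df}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Bs}{\mathrm{Bs}}

\title{Theta expression of the inverse period mapping\\ for hyperk\"ahler fourfolds of Kummer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We invert the period mapping of a locally complete family of hyperk\"ahler fourfolds. For every fourfold of Kummer type with a nef line bundle of square $2$ and divisibility $2$, the coefficients of its cubic equations in $\PP^8$ are the five Hermitian theta constants of its period. We also determine the exact periods of an algebraically normalized symplectic form.
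\end{abstract}

\section*{Introduction}

The theta series of the Eisenstein integers are the coefficients of a plane cubic. Namely, the elliptic curve $\C/(\Z+\Z\tau)$ has the Hesse equation
\begin{align}\label{Hesse}
(X_0^3+X_1^3+X_2^3 : 3X_0X_1X_2)=(\Theta_0(\tau):\Theta_1(\tau)),
\end{align}
where $\Theta_0,\Theta_1$ are the Hermitian theta constants of degree $1$. In degree $2$ there are five such constants $\Theta_0(W),\dots,\Theta_4(W)$, on which the modular group acts through the Burkhardt group (\cite{DK}, \cite{FSM}). Nagano and Shiga \cite{NS} proved that their Burkhardt invariants are the coefficients of a family of elliptic $K3$ surfaces. However, neither the five constants nor the group can be seen in the equation of these surfaces. In this paper we prove the counterpart of (\ref{Hesse}) in degree $2$. The varieties which take the place of the cubic curves are hyperk\"ahler fourfolds.

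Let us recall what is known about them. Let $X$ be a fourfold of generalized Kummer type and $L$ a polarization of square $2$ and divisibility $2$. O'Grady \cite{OG} showed that $H^0(X,L)$ is the $9$-dimensional representation of a Heisenberg group. This group has five invariant cubic forms $C_0,\dots,C_4$. Agostini, Beri, Giovenzana and R\'ios Ortiz \cite{ABGR} studied the mapping to $\PP^8$ for the Kummer fourfold of a Jacobian. Recently Giovenzana, Rojas and Song \cite{GRS} proved that a general $X$ is a component of a complete intersection of invariant cubics. Their theorem is an input to our argument. For the study of moduli spaces of Kummer type by modular forms, see \cite{BBFW}.

Our main result (Theorem \ref{Main}) determines the equations from the period. If $X$ has the period $W$, then
\begin{align}\label{Intro}
(C_0:C_1:C_2:C_3:C_4)=(\Theta_0(W):\Theta_1(W):\Theta_2(W):\Theta_3(W):\Theta_4(W))
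\end{align}
on $X$, and $X$ is birational to a distinguished component of the locus (\ref{Intro}). This holds for every member, even if $L$ is only nef. Moreover, the equations single out a symplectic form, and its period vector is exactly $(2\pi i)^2$ times the standard vector attached to $W$. To our knowledge, no such inversion was known for a locally complete family of hyperk\"ahler manifolds of dimension greater than $2$.

\begin{table}[h]
\centering
\begin{tabular}{cccc}
\toprule
Degree & Reflection group & Varieties & Coefficients\\
\midrule
$1$ & No.4 & cubic curves (classical) & $\Theta_0,\Theta_1$\\
$2$ & No.33 & $K3$ surfaces \cite{NS} & invariants of $\Theta_0,\dots,\Theta_4$\\
$2$ & No.33 & hyperk\"ahler fourfolds (this paper) & $\Theta_0,\dots,\Theta_4$\\
\bottomrule
\end{tabular}
\caption{Hermitian theta constants as coefficients of equations}
\end{table}

The paper is arranged as follows. Section 1 collects the known results that we use. In Section 2 we treat Kummer fourfolds of Jacobians by theta functions. In Section 3 we show that the fibres of $(C_0:\dots:C_4)$ have smooth branches through one fixed point of $\PP^8$ (Theorem \ref{Branch}). In Section 4 this gives a lower bound for the volume, which forces modular forms to be polynomials in the coefficients. We then identify these polynomials.

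As consequences, we obtain an explicit Torelli theorem, the discriminant of the family, and the $K3$ surface of \cite{NS} attached to a given fourfold (Corollary \ref{CorTorelli}). The normalization is defined over $\Q$, so it also gives the periods of fourfolds over number fields (Corollary \ref{CorQ}). Our results concern degree $2$ and the field $\Q(\sqrt{-3})$ only.

\section{Hermitian modular forms and fourfolds of Kummer type}

We write $\e(x)=e^{2\pi i x}$ and $\omega=\e(1/3)$.

\subsection{Theta constants and Burkhardt invariants}

Let $A=U\oplus U\oplus A_2(-1)$, with the quadratic form $2\xi_1\xi_2+2\xi_3\xi_4-2(\xi_5^2-\xi_5\xi_6+\xi_6^2)$. Let $\mathbb{H}_I$ be the Hermitian upper half space of degree $2$. Put $\rho=\e(1/6)$. For
$$
W=\begin{pmatrix}\xi_3&\rho\xi_5+\bar\rho\xi_6\\ \bar\rho\xi_5+\rho\xi_6&\xi_4\end{pmatrix}\in\mathbb{H}_I,
\quad\text{set}\quad Z(W)=(1,-\det W,\xi_3,\xi_4,\xi_5,\xi_6).
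$$
This identifies $\mathbb{H}_I$ with a component $\D$ of the period domain of $A$. Let $\D^*$ be the cone over $\D$. The symmetric matrices form the Siegel half space $\mathfrak{S}_2\subset\mathbb{H}_I$.

Let $p_0,\dots,p_4$ be $(0,0),(1,0),(0,1),(1,-1),(1,1)$, and set
$$
\Theta_k(W)=\sum_{g\in\Z[\omega]^2+p_k/\sqrt{-3}}\e(\bar g\,W\,{}^tg),\qquad \Theta=(\Theta_0,\dots,\Theta_4).
$$
Let $G\subset GL_5(\C)$ be the Burkhardt group, a simple group of order $25920$. The reflection group $G_{33}=G\times\{\pm1\}$ has $45$ reflections, all conjugate. Its invariants are freely generated by the Burkhardt invariants $B_j$, $j\in\{4,6,10,12,18\}$, which we normalize as in \cite{NS}, Section 4.3. The formulas there show that
\begin{align}\label{Line}
B_{10}(a)=B_{12}(a)=B_{18}(a)=0\quad\text{if}\quad a_2=a_3=a_4=0.
\end{align}
Define functions on $\D^*$ by $\BB_j(cZ(W))=c^{-j}B_j(\Theta(W))$.

\begin{thm}[\cite{DK}, \cite{N}, \cite{NS}]\label{Known}
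(1) The $\BB_j$ are modular forms for $O^+(A)$, and $\BB_{10}$ is a cusp form. They identify $\D/O^+(A)$ with
$$
\mathcal{T}=\PP(4,6,10,12,18)-\{B_{10}=B_{12}=B_{18}=0\}.
$$
The $K3$ surface $S(t)$ of \cite{NS} with the period $Z$ has the parameter
$$
(t_4:t_6:t_{10}:t_{12}:t_{18})=(-3\BB_4:-2\BB_6:2^9\cdot3\,\BB_{10}:2^9\BB_{12}:-2^{16}\BB_{18}).
$$
(2) The image of $\mathfrak{S}_2$ is $\{B_{18}=0\}$. On $\mathfrak{S}_2$ the other four forms are algebraically independent.

\noindent(3) The branch divisor of $\D\to\mathcal{T}$ is $\{t_{18}\,d_{90}(t)=0\}$. Here $d_{90}$ has weight $90$ and contains both monomials $t_{10}^9$ and $t_{10}^6t_{12}t_{18}$.
\end{thm}

\subsection{Fourfolds of Kummer type}

By a \emph{pair} $(X,L)$ we mean a hyperk\"ahler fourfold $X$ of generalized Kummer type with a nef line bundle $L$ of Beauville--Bogomolov square $2$ and divisibility $2$. Then
$$
H^2(X,\Z)=\Z L\oplus L^\perp,\qquad L^\perp\simeq A,\qquad h^0(L)=9,
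$$
and $L$ has no higher cohomology. For a symplectic form $\sigma$, choose an isometry $\psi:L^\perp\to A$ with $\psi(\sigma)\in\D^*$. The numbers $\BB_j(\sigma):=\BB_j(\psi(\sigma))$ do not depend on $\psi$.

\begin{prop}\label{Torelli}
Every point of $\D$ is the period of a pair. The bundle $L$ is ample if and only if $\BB_{18}(\sigma)\neq0$. The period mapping identifies the moduli space of ample pairs with $\mathcal{T}-\{B_{18}=0\}$.
\end{prop}

\begin{proof}
This is a special case of the surjectivity of the period mapping and the global Torelli theorem \cite{M1}. Two points have to be checked.

First, the monodromy group is the kernel of $\det\cdot\chi$ on $O^+(H^2(X,\Z))$, where $\chi$ is the action on the discriminant group (\cite{M2}, \cite{Mo}). It does not contain the isometry which is $1$ on $L$ and $-1$ on $L^\perp$. So, for a Hodge isometry $g:L^\perp\to L'^\perp$, one of $\pm g$ extends to a parallel transport operator sending $L$ to $L'$.

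Second, the wall divisors are the classes of square $-6$ and divisibility $2$, $3$ or $6$ (\cite{Y}; see \cite{MTW}, Section 1.2). Only divisibility $3$ occurs in $A$. By Eichler's criterion these vectors form one orbit, and their hyperplanes are the translates of $\mathfrak{S}_2$.
\end{proof}

\subsection{Invariant cubics}

Let $X_n$ $(n\in\F_3^2)$ be coordinates on $\PP^8$. Let $H\subset PGL_9(\C)$ be generated by
$$
X_n\mapsto X_{n+l},\qquad X_n\mapsto\omega^{n\cdot l}X_n\quad(l\in\F_3^2),\qquad \iota:X_n\mapsto X_{-n}.
$$
We denote by $\eta$ the element $X_n\mapsto\omega^{n_2}X_n$. The Heisenberg invariant cubics have the basis
$$
C_k=\sum_{n\in\F_3^2}X_nX_{n+p_k}X_{n-p_k}\qquad(k=0,\dots,4).
$$
Put $C=(C_0,\dots,C_4)$. For a quadratic form $q$ on $\F_3^2$, the substitution $X_n\mapsto\omega^{q(n)}X_n$ multiplies $C_k$ by $\omega^{2q(p_k)}$. The Fourier transform on $\F_3^2$ acts on $C$ by $-27\Psi(J)$, in the notation of \cite{NS}, Section 4.3. Hence every element of $G$ is induced, up to a scalar, by a projective transformation of $\PP^8$.

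The automorphisms of $X$ acting trivially on $H^2(X,\Z)$ form a group $\mathrm{Aut}_0(X)\simeq\F_3^4\rtimes\{\pm1\}$, which is locally constant in families (\cite{BNS}, \cite{HT}).

\begin{df}
A basis of $H^0(X,L)$ is a \emph{theta basis} if the associated mapping $\varphi:X\dashrightarrow\PP^8$ transforms $\mathrm{Aut}_0(X)$ into $H$.
\end{df}

Projective representations of finite groups are rigid, and $H$ is irreducible. So, in a family of pairs, the theta bases up to scalars form a finite unramified covering of the base.

For a Jacobian surface $J$, let $K_2(J)$ be its Kummer fourfold. Let $\theta$ be the class induced by the principal polarization, and let $2\delta$ be the exceptional divisor of the Hilbert--Chow morphism. Put $L_0=2\theta-\delta$.

\begin{thm}\label{Input}
(1) (\cite{ABGR}, Theorem B) The bundle $L_0$ is globally generated. Its mapping to $\PP^8$ contracts one divisor onto the surface $J$, embedded by third order theta functions, and is an embedding elsewhere.

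\noindent(2) (\cite{GRS}) For a general pair, $\varphi(X)$ lies on four linearly independent invariant cubics.
\end{thm}

\section{Geometric construction on the Siegel locus}

Let $\Omega=(\tau_{\mu\nu})\in\mathfrak{S}_2$ be general and let $J=\C^2/(\Z^2+\Omega\Z^2)$. Put $m=(\frac12,0)$ and $\Omega[\nu]=\nu\,\Omega\,{}^t\nu$. Set
\begin{align*}
\vartheta(u)&=\sum_{\nu\in\Z^2+m}\e\big(\tfrac12\Omega[\nu]+\nu\cdot(u+m)\big),\\
y_n(u)&=\sum_{\nu\in\Z^2+m+n/3}\e\big(\tfrac32\Omega[\nu]+3\nu\cdot(u+m)\big),
\end{align*}
and $y=(y_n)_{n\in\F_3^2}$. The function $\vartheta$ is odd, and $y_n(-u)=-y_{-n}(u)$. For $l\in\Z^2$ we have
\begin{align}\label{Trans}
\begin{split}
y_n(u+l/3)&=\e(m\cdot l)\,\omega^{n\cdot l}\,y_n(u),\\
y_n(u+\Omega l/3)&=\e\big(-\tfrac16\Omega[l]-l\cdot(u+m)\big)\,y_{n+l}(u).
\end{split}
\end{align}
For $u_0+u_1+u_2=0$, with indices modulo $3$, we define
$$
\Phi(u_0,u_1,u_2)=\sum_{r=0}^2\alpha_r\,y(u_r),\qquad \alpha_r=\vartheta(u_{r+1}-u_{r+2}).
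$$

\begin{prop}\label{Siegel}
The components of $\Phi$ form a theta basis of $H^0(K_2(J),L_0)$, and
\begin{align}\label{Cubic}
C_k(\Phi)=-\Theta_k(\Omega)\sum_{r=0}^2\vartheta(3u_r)\,\alpha_r^3 .
\end{align}
\end{prop}

\begin{proof}
We have the identity of quadratic forms $3u_0^2+(u_1-u_2)^2=2(u_0^2+u_1^2+u_2^2)$. It shows that each term of $\Phi$ has the automorphy factor of a product of second order theta functions of $u_0,u_1,u_2$. The signs due to the characteristic cancel. Since $\vartheta$ is odd, $\Phi$ is alternating. So its components are sections of $2\theta-\delta$.

Translate $(u_0,u_1,u_2)$ by $(x,x,-2x)$, where $x=l/3$ or $x=\Omega l/3$. By (\ref{Trans}), the three terms undergo the same transformation, which is a generator of $H$. Also $\Phi_n(-u)=\Phi_{-n}(u)$. We will see in Lemma \ref{Local} that $\Phi\neq0$. As $H$ is irreducible, the components form a theta basis.

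To prove (\ref{Cubic}), we use the classical method of multiplying theta series. In the series
$$
\sum_n y_n(u)\,y_{n+p_k}(v)\,y_{n-p_k}(w),
$$
with summation variables $\nu_0,\nu_1,\nu_2$, put
$$
N=\nu_0+\nu_1+\nu_2,\qquad d_1=\nu_1-\nu_0,\qquad d_2=\nu_2-\nu_0.
$$
These run independently over $\Z^2+m$, $\Z^2+p_k/3$ and $\Z^2-p_k/3$. The quadratic part of the exponent becomes
$$
\tfrac12\Omega[N]+\Omega[d_1]-d_1\Omega\,{}^td_2+\Omega[d_2].
$$
Since $\e(2N\cdot m)=-1$, the sum over $N$ is $-\vartheta(u+v+w)$. Averaging over $\pm p_k$, we obtain for the symmetric trilinear form of $C_k$
$$
C_k(y(u),y(v),y(w))=-\vartheta(u+v+w)\,g_k(u,v,w).
$$
Here $g_k$ is symmetric, even, and invariant under simultaneous translations. The substitution $g=d_1+\omega d_2$ gives $g_k(0,0,0)=\Theta_k(\Omega)$.

Now expand $C_k(\Phi)$. The three pure cubes give the right hand side of (\ref{Cubic}). The term with $\alpha_0\alpha_1\alpha_2$ vanishes because $\vartheta(0)=0$. Finally,
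$$
\vartheta(2u_0+u_1)=-\alpha_1,\qquad \vartheta(u_0+2u_1)=\alpha_0,\qquad g_k(u_0,u_0,u_1)=g_k(u_0,u_1,u_1).
$$
So the terms with $\alpha_0^2\alpha_1$ and $\alpha_0\alpha_1^2$ cancel. The other mixed terms cancel in the same way.
\end{proof}

We rename the coordinates as
$$
P_r=X_{(r,0)},\qquad Q_r=X_{(r,1)},\qquad R_r=X_{(-r,2)}\qquad(r\in\F_3).
$$
Let $o\in\PP^8$ be the point
$$
(P_0,P_1,P_2)=(0,1,-1),\qquad Q=R=0.
$$
It is an isolated point of the common fixed locus of $\eta$ and $\iota$. Near $o$ we always use the chart $P_1=1$.

Let $\varepsilon=(0,\frac13)$ and $x=\{0,\varepsilon,-\varepsilon\}\in K_2(J)$. This is an isolated fixed point of $\eta$, and it is fixed by $\iota$. We take local coordinates $p,p'\in\C^2$ at $x$ by
$$
(u_0,u_1,u_2)=(v_0,\ \varepsilon+v_1,\ -\varepsilon+v_2),\qquad v_r=\omega^rp+\omega^{-r}p'.
$$
They correspond to the two eigenspaces of $\eta$.

Let $\sigma_0$ be the symplectic form induced by $\sum_r du_{r,1}\wedge du_{r,2}$. Then
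\begin{align}\label{Sigma0}
\sigma_0((p,0),(0,p'))=3\det(p,p').
\end{align}
The primitive cohomology $U\oplus U\oplus\langle-2\rangle$ of $J$ embeds into $L_0^\perp\simeq A$ by sending the last generator to a root. Hence $\sigma_0$ has the period $Z(\Omega)$.

\begin{lem}\label{Local}
We have $\varphi(x)=o$. In the chart $P_1=1$,
$$
C\circ\varphi=s\,\Theta(\Omega),\qquad s=3\kappa(\Omega)\det(p,p')+(\text{higher terms}),
$$
where
$$
\kappa(\Omega)=\frac{\sqrt{-3}\,\det(\nabla\vartheta(0),\nabla\vartheta(-\varepsilon))}{3\,\vartheta(-\varepsilon)\,y_{(1,0)}(0)^3}.
$$
If $\tau_{12}\notin\Z$ is fixed and $\tau_{11},\tau_{22}\to i\infty$, then $\kappa(\Omega)\to(2\pi i)^2$.
\end{lem}

\begin{proof}
The vector $3\varepsilon$ is a period of $\vartheta$, so $\alpha_r=\vartheta(-\varepsilon+v_{r+1}-v_{r+2})$. By (\ref{Trans}), the vector $\Phi(x)$ is $3\vartheta(-\varepsilon)y_{(1,0)}(0)$ times the vector defining $o$.

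Put $\ell=\nabla\vartheta(0)$ and $\ell'=\nabla\vartheta(-\varepsilon)$. The linear part of $-\sum\vartheta(3u_r)\alpha_r^3$ vanishes, because $\sum v_r=0$. We have $v_{r+1}-v_{r+2}=\sqrt{-3}(\omega^rp-\omega^{-r}p')$. So the quadratic part is
$$
-9\vartheta(-\varepsilon)^2\sum_r\ell(v_r)\,\ell'(v_{r+1}-v_{r+2})
=27\sqrt{-3}\,\vartheta(-\varepsilon)^2\det(\ell,\ell')\det(p,p').
$$
Division by $P_1^3$ gives the formula.

Put $c=-2\e(\tau_{11}/8)$ and $h=\e(\tau_{22}/2)\sin\pi\tau_{12}$. The leading terms of the series are
\begin{gather*}
\ell\sim c\,(\pi,\ 4\pi ih),\qquad \ell'\sim c\,(\pi,\ -2\pi ih),\\
\vartheta(-\varepsilon)\sim-\sqrt{-3}\,ch,\qquad y_{(1,0)}(0)\sim-i\,\e(\tau_{11}/24).
\end{gather*}
Thus none of the factors of $\kappa$ vanishes identically, and $\kappa\to-4\pi^2$.
\end{proof}

\section{Fibres of the cubic mapping}

Let $\Bs\subset\PP^8$ be the common zero locus of the $C_k$. For $a\in\C^5-\{0\}$, set
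$$
F_a=\{X\in\PP^8\mid C(X)\in\C a\}.
$$
Put $E=(E_0,E_1,E_2)=(C_2,C_4,C_3)$ and $b=(b_0,b_1,b_2)=(a_2,a_4,a_3)$. By (\ref{Line}) and Theorem \ref{Known} (1), we have $b\neq0$ whenever $a=\Theta(W)$.

At $o$ we have $dC_0=3\,dP_2$ and $dC_1=-3\,dP_0$. So $(C_0,C_1,Q,R)$ is a system of local coordinates. Moreover,
\begin{align}\label{Cross}
E_c=3\sum_rP_rQ_{c+r}R_{c-r},\qquad\text{hence}\qquad E=3\,Q\times R+(\text{higher terms}),
\end{align}
where $\times$ is the vector product. Let $N_b$ be the $4$-dimensional subspace of the tangent space at $o$ given by $dC_0=dC_1=0$ and $b\cdot Q=b\cdot R=0$.

\begin{lem}\label{Syzygy}
There are holomorphic germs $f,f'$ with values in $\C^3$ and $h,h'$ with values in $\C^2$ at $o$ such that
$$
f\cdot E+h\cdot(C_0,C_1)=0,\qquad f'\cdot E+h'\cdot(C_0,C_1)=0,
$$
and such that $f-Q$, $f'-R$, $h$, $h'$ vanish to order at least $2$.
\end{lem}

\begin{proof}
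We first show that $\dim_o\Bs\geq4$. Take $a=\Theta(\Omega)$ as in Lemma \ref{Local}. The quadratic part $s_2$ of $s$ is nondegenerate. By (\ref{Cross}), we have $3\,Q\times R=s_2\,b$ on the image of $d\varphi_x$. Hence $d\varphi_x$ is injective. Taking scalar products with $Q$ and $R$, we see that its image is $N_b$.

So $\varphi(\{s=0\})$ is an irreducible $3$-dimensional germ in $\Bs$ with Zariski tangent space $N_b$. The point $[b]\in\PP^2$ varies with $\Omega$, since $\Theta_4/\Theta_2$ is not constant. Thus $\Bs$ contains infinitely many such germs, and $\dim_o\Bs\geq4$.

Now work in the local ring of $\{C_0=C_1=0\}$, with maximal ideal $\mathfrak{m}$. Put $I=(E_0,E_1,E_2)$. The components of $Q\times R$ generate a prime ideal of dimension $4$. The ideal of initial forms of $I$ contains this ideal and has dimension at least $4$. Therefore the two ideals are equal. In other words, the $E_c$ form a standard basis of $I$, and so $I\cap\mathfrak{m}^4=\mathfrak{m}^2I$.

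Since $Q\cdot E\in I\cap\mathfrak{m}^4$, there is $f=Q+(\text{order}\geq2)$ with $f\cdot E=0$ on $\{C_0=C_1=0\}$. On $\PP^8$, the function $f\cdot E$ then lies in the ideal $(C_0,C_1)$ and has order at least $3$. This gives $h$. The same argument applied to $R\cdot E$ gives $f'$ and $h'$.
\end{proof}

\begin{thm}\label{Branch}
Suppose that $b\neq0$. Near $o$, the closure of $F_a-\Bs$ is a smooth $4$-dimensional germ $V_a$ with tangent space $N_b$. Locally in $a$, the $V_a$ form a smooth family of polydiscs of a fixed size, and $F_a=V_a\cup\Bs$ in a fixed neighbourhood of $o$.
\end{thm}

\begin{proof}
We may assume that $b_0\neq0$, the other cases being alike. Put $s=E_0/b_0$ and define $V_a$ by
\begin{gather*}
C_0=a_0s,\qquad C_1=a_1s,\\
f\cdot b+h\cdot(a_0,a_1)=0,\qquad f'\cdot b+h'\cdot(a_0,a_1)=0.
\end{gather*}
The linear parts of these equations define $N_b$. By the implicit function theorem, the $V_a$ form a smooth family with coordinates $Q_1,Q_2,R_1,R_2$.

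On $F_a$ we have $C=sa$. So Lemma \ref{Syzygy} gives $F_a-\Bs\subset V_a$. Conversely, on $V_a$ the same lemma gives
$$
f\cdot(E-sb)=f'\cdot(E-sb)=0.
$$
These are two linear equations in $E_1-sb_1$ and $E_2-sb_2$. Their determinant has the initial form $Q_1R_2-Q_2R_1\neq0$. Hence $E=sb$ on $V_a$, that is, $V_a\subset F_a$. Finally, $s$ has the initial form $3(Q_1R_2-Q_2R_1)/b_0$ on $V_a$. So $V_a\not\subset\Bs$.
\end{proof}

\begin{df}
For $b\neq0$, let $Y_a$ be the Zariski closure of $V_a$. It is a $4$-dimensional irreducible component of $F_a$. Define $s_2$ on $N_b$ by $3\,Q\times R=s_2(Q,R)\,b$, and put
$$
\varpi_a((Q,R),(Q',R'))=s_2(Q,R')-s_2(Q',R).
$$
\end{df}

This is a symplectic form on $N_b$, and $\varpi_{ca}=c^{-1}\varpi_a$. For example, if $a_2\neq0$, then
$$
\varpi_a=\frac{3}{a_2}\,(dQ_1\wedge dR_2-dQ_2\wedge dR_1).
$$

\begin{lem}\label{Unique}
Every alternating form on $N_b$ which is invariant under $\eta$ and $\iota$ is a multiple of $\varpi_a$.
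\end{lem}

\begin{proof}
We have $\eta(Q,R)=(\omega Q,\omega^2R)$ and $\iota(Q,R)=(-R,-Q)$. By $\eta$-invariance, the form is given by a pairing $\beta(Q,R)$ on the plane $b^\perp$. By $\iota$-invariance, $\beta$ is alternating. So $\beta$ is a multiple of $s_2$.
\end{proof}

\section{Theta expression of inverse period mapping}

\subsection{Modular forms as polynomials in the coefficients}

A meromorphic mapping from a manifold to a projective variety is holomorphic outside codimension $2$. Hence a holomorphic form on a smooth projective model of $Y_a$ induces a holomorphic form on $V_a$, and we can speak of its value at $o$.

\begin{prop}\label{Rational}
For general $a$, the following hold.

(1) The set $F_a-\Bs$ is irreducible. Its closure $Y_a$ is the image of an ample pair $(X,L)$ under the birational morphism given by a theta basis.

(2) There is a unique symplectic form $\sigma_a$ on $X$ with the value $\varpi_a$ at $o$.

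(3) The functions $T_j(a)=\BB_j(\sigma_a)$ are algebraically independent rational functions of $a$, homogeneous of degree $j$.
\end{prop}

\begin{proof}
By Theorem \ref{Branch}, the mapping $\PP^8-\Bs\to\PP^4$ is dominant. Its monodromy permutes the components of a general fibre transitively. Exactly one component has $o$ in its closure. So the general fibre is irreducible.

Consider the local universal deformation $(X_t,L_t)$ of $(K_2(J),L_0)$, with $\Omega$ general. The theta basis $\Phi$ deforms. By Theorem \ref{Input} (1), each $\varphi_t$ is a birational morphism onto its image. The point $x$ deforms to a point $x_t$ fixed by $\eta$ and $\iota$. Since $o$ is an isolated fixed point, $\varphi_t(x_t)=o$. Also $\varphi_t$ is an immersion at $x_t$, as it is for $t=0$.

By Theorem \ref{Input} (2) and continuity, the sections $C_k\circ\varphi_t$ span a space of dimension at most $1$. For $t=0$, and so for small $t$, the dimension is $1$. Thus
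$$
C\circ\varphi_t=s_t\,a(t),\qquad a(0)=\Theta(\Omega),
$$
with $a(t)$ holomorphic. Then $\varphi_t$ identifies the germ of $X_t$ at $x_t$ with $V_{a(t)}$. The automorphisms $\eta$ and $\iota$ are symplectic. By Lemma \ref{Unique}, there is a unique symplectic form $\sigma(t)$ with the value $\varpi_{a(t)}$ at $x_t$. It depends holomorphically on $t$. By (\ref{Sigma0}) and Lemma \ref{Local},
\begin{align}\label{Initial}
\sigma(0)=\pm\kappa(\Omega)\,\sigma_0 .
\end{align}

Ample pairs with a theta basis are parametrized by an algebraic variety, and their period mapping is algebraic. The properties just proved are constructible, so they hold on a dense Zariski open subset of a component which dominates the moduli space. Two such pairs with the same $[a]$ are both birational to $Y_a$. A birational mapping of hyperk\"ahler manifolds is an isomorphism in codimension $1$ and induces a Hodge isometry on $H^2$. Here it respects the line bundles and the normalized forms. So $a$ determines all $\BB_j(\sigma_a)$. Since the moduli space has dimension $4$, the points $[a]$ fill a dense subset of $\PP^4$, and (1), (2) and the rationality in (3) follow.

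The homogeneity follows from $\sigma_{ca}=c^{-1}\sigma_a$. The $T_j$ are algebraically independent because they define a dominant mapping to $\mathcal{T}$.
\end{proof}

\begin{prop}\label{Polynomial}
The functions $T_j$ are $G$-invariant polynomials.
\end{prop}

\begin{proof}
Fix $a^*$ with $b^*\neq0$, and let $a$ be a general point near $a^*$. On the polydisc $V_a$, write $\sigma_a^2=\lambda_a\,dz_1\wedge\dots\wedge dz_4$. The function $\lambda_a$ is holomorphic. Its value at $o$ is given by $\varpi_a^2$, so $|\lambda_a(o)|$ is bounded away from $0$. The polydiscs have a fixed size. Hence the mean value inequality gives
$$
\int_X\sigma_a^2\wedge\bar\sigma_a^2\ \geq\ \int_{V_a}\sigma_a^2\wedge\bar\sigma_a^2\ \geq\ c>0,
$$
with $c$ independent of $a$. By the Fujiki relation, the first integral is a constant multiple of $(\sigma_a,\bar\sigma_a)^2$. So $(\sigma_a,\bar\sigma_a)$ is bounded away from $0$.

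If $F$ is a cusp form of weight $k$, then $|F(Z)|^2(Z,\bar Z)^k$ is bounded on $\D^*$. Therefore $F(\sigma_a)$ is bounded near $a^*$. We apply this to $F=\BB_{10}\BB_j^N$. It follows that the rational function $T_{10}T_j^N$ is regular at $a^*$ for every $N\geq0$. Since $T_{10}\neq0$, the function $T_j$ has no polar divisor through $a^*$. The set $\{b=0\}$ has codimension $3$. So $T_j$ is a polynomial.

Let $g\in G$. For general $a$, the varieties $Y_a$ and $Y_{ga}$ are projectively equivalent, by Section 1.3 and Proposition \ref{Rational} (1). So $(T_j(a))_j$ and $(T_j(ga))_j$ define the same point of $\mathcal{T}$. Write $T_j=\mu^{j/2}T_j'$ for all $j$, with polynomials $T_j'$ and a polynomial $\mu$ of maximal degree. Then $T_j'\circ g=\zeta^{j/2}T_j'$ for a rational function $\zeta$. By the maximality of $\mu$, the function $\zeta$ has neither zeros nor poles. So it is constant. As $G$ is simple, the $T_j'$ are invariant.

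The nonzero invariant $T_4'$ has degree $4-2\deg\mu$. There is no invariant of degree $2$. If $\deg\mu=2$, then all $T'_j$ are constant, contrary to the algebraic independence. Hence $\mu$ is constant.
\end{proof}

\subsection{Determination of the polynomials}

\begin{prop}\label{Identify}
For every $j$, we have $T_j=(2\pi i)^{-2j}B_j$.
\end{prop}

\begin{proof}
In the deformation used in Proposition \ref{Rational}, we have $T_j(a(t))=\BB_j(\sigma(t))$ for general $t$. Both sides are continuous at $t=0$. By (\ref{Initial}),
\begin{align}\label{Restrict}
T_j(\Theta(\Omega))=\kappa(\Omega)^{-j}B_j(\Theta(\Omega)).
\end{align}
By Proposition \ref{Polynomial}, $T_4$ and $T_6$ are constant multiples of $B_4$ and $B_6$. Hence $\kappa^2$ is constant, and Lemma \ref{Local} gives $\kappa^2=(2\pi i)^4$.

By (\ref{Restrict}) and Theorem \ref{Known} (2), the invariant $(2\pi i)^{2j}T_j-B_j$ is divisible by $B_{18}$. This proves the assertion for $j\leq12$. It also gives $(2\pi i)^{36}T_{18}=\gamma B_{18}$ with a constant $\gamma\neq0$.

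As in \cite{NS}, we fix the last constant by means of $d_{90}$. Let $\Pi$ be the product of the $45$ linear forms defining the mirrors of $G_{33}$, and write $\Pi^2=\Delta(B_4,\dots,B_{18})$. The polynomial $\Delta$ is irreducible of weight $90$. Put
$$
\Delta_\gamma=\Delta(B_4,B_6,B_{10},B_{12},\gamma^{-1}B_{18}).
$$
Take a general point of a component of the inverse image of $\{\Delta_\gamma=0\}$ in $\D$. It is the period of an ample pair, and theta bases extend over its deformation space. So $[a]$ is a meromorphic mapping there. Moving the point along the divisor if necessary, we can represent $[a]$ by a nowhere vanishing holomorphic vector $a^0$. For a holomorphic family of symplectic forms $\sigma$, we then have
$$
\BB_j(\sigma)=\zeta^{j/2}\,T_j(a^0)
$$
with a meromorphic function $\zeta$. Neither the $\BB_j(\sigma)$ nor the $T_j(a^0)$ have a common zero. So $\zeta$ is a unit, and the pull-back of $\Delta_\gamma$ is a unit times $\Pi(a^0)^2$.

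Thus $\D\to\mathcal{T}$ is branched along $\{\Delta_\gamma=0\}$. By Theorem \ref{Known} (3), $\Delta_\gamma$ is proportional to $d_{90}$. The pull-back of $\Delta_1$ is $\Pi(\Theta)^2$, so $\Delta_1$ is also proportional to $d_{90}$. Comparing the coefficients of $t_{10}^9$ and $t_{10}^6t_{12}t_{18}$, we obtain $\gamma=1$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{Main}
Let $X$ be a hyperk\"ahler fourfold of generalized Kummer type, and let $L$ be a nef line bundle of square $2$ and divisibility $2$. Let $\sigma$ be a symplectic form and $\psi:L^\perp\to A$ an isometry such that
$$
\psi(\sigma)=(2\pi i)^2Z(W),\qquad W\in\mathbb{H}_I .
$$
Put $a=\Theta(W)$. Then there is a theta basis $(X_n)$ of $H^0(X,L)$ with the following properties.

(1) There is a nonzero section $s\in H^0(X,L^{\otimes3})$ such that
$$
\sum_{n\in\F_3^2}X_nX_{n+p_k}X_{n-p_k}=\Theta_k(W)\,s\qquad(k=0,\dots,4).
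$$

(2) The basis maps $X$ birationally onto $Y_a$.

(3) The value of $\sigma$ at $o$ is $\pm\varpi_a$.
\end{thm}

\begin{proof}
First let $W$ be general. Let $(X',L')$ be the pair attached to $a$ by Proposition \ref{Rational}. By Proposition \ref{Identify},
$$
\BB_j(\sigma_a)=(2\pi i)^{-2j}B_j(\Theta(W))=\BB_j(\sigma).
$$
By Proposition \ref{Torelli}, we have $(X',L')\simeq(X,L)$. Then $\sigma_a=c\sigma$ with $c^4=c^6=1$, so $c=\pm1$. This proves the theorem for general $W$.

For an arbitrary pair, choose a deformation $\mathcal{X}\to D$ over a small disc, with central fibre $X$, such that all but countably many fibres are general. Let $W_t$ be the periods and $a(t)=\Theta(W_t)$. Normalize the relative symplectic form $\sigma_t$ by $\psi(\sigma_t)=(2\pi i)^2Z(W_t)$. Up to scalars there are finitely many theta bases over $D$. So one of them has the properties (1), (2), (3) for uncountably many $t$. For this basis, the identities in (1) hold for all $t$, with a section $s_t$ which might vanish at $t=0$. Moreover, the meromorphic mapping $\varphi:\mathcal{X}\dashrightarrow\PP^8\times D$ is generically injective.

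Let $\mathcal{V}\to D$ be the smooth family of the polydiscs $V_{a(t)}$. The image of the graph of $\varphi$ contains $\mathcal{V}$. So the inverse of $\varphi$ gives a meromorphic mapping $\phi:\mathcal{V}\dashrightarrow\mathcal{X}$ over $D$. It is holomorphic outside codimension $2$. Hence $\phi^*\sigma_t$ extends to a holomorphic relative $2$-form on $\mathcal{V}$. Its value at $(o,t)$ is $\pm\varpi_{a(t)}$ for uncountably many $t$, and therefore for all $t$.

In particular, this form is nondegenerate near $(o,0)$. So $\phi$ is a local isomorphism at a general point of $V_a$, and $\varphi$ is its local inverse. Thus $\varphi$ maps $X$ dominantly to $Y_a$. Since $Y_a\not\subset\Bs$, we have $s_0\neq0$. This proves (1).

Suppose that a general point $v\in V_a-\Bs$ had two preimages in $X$. We may assume that $\varphi$ is an immersion at both. By Theorem \ref{Branch}, the union of the $F_{a(t)}$ coincides with $\mathcal{V}$ near $(v,0)$. Then $\varphi$ would map neighbourhoods of both preimages in $\mathcal{X}$ onto neighbourhoods of $(v,0)$ in $\mathcal{V}$. This contradicts the generic injectivity. So (2) holds, and (3) follows from the value of $\phi^*\sigma_t$ at $(o,0)$.
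\end{proof}

\subsection{Relation to $K3$ surfaces and $\Q$-rationality}

Suppose that $B_{10}(a),B_{12}(a),B_{18}(a)$ are not all zero. By Theorem \ref{Known} (1) and the action of the modular group on $\Theta$, we can write $a=c\,\Theta(W)$ with $c\in\C^*$ and $W\in\mathbb{H}_I$. Combining Theorem \ref{Main} with Proposition \ref{Torelli} and Theorem \ref{Known}, we obtain the following.

\begin{cor}\label{CorTorelli}
For every such $a$, the variety $Y_a$ is the birational image of a pair $(X,L)$.

(1) The bundle $L$ is ample if and only if $B_{18}(a)\neq0$.

(2) Two ample pairs are isomorphic if and only if their points $[a]\in\PP^4$ lie in the same orbit of the Burkhardt group.

(3) The lattice $L^\perp$ has the same period as the lattice polarized $K3$ surface $S(t)$ with
$$
t=\big(-3B_4(a):-2B_6(a):2^9\cdot3\,B_{10}(a):2^9B_{12}(a):-2^{16}B_{18}(a)\big).
$$
\end{cor}

The theta constants are also the coefficients of a $K3$ surface inside $X$. Let $\PP^3\subset\PP^8$ be the space of odd vectors $z$, that is, $z_{-n}=-z_n$. Consider the classical alternating matrix
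$$
M(z)=(z_{p_l+p_k}\,z_{p_l-p_k})_{0\leq k,l\leq4}.
$$
Let $\mathrm{Pf}(z)=(\mathrm{Pf}_0,\dots,\mathrm{Pf}_4)$ be the vector of its signed principal Pfaffians of size $4$. Its entries are Burkhardt's five quartics \cite{B}, and $\mathrm{Pf}(z)M(z)=0$.

\begin{cor}
For general $W$, the quartic surface
$$
\sum_{k=0}^4\Theta_k(W)\,\mathrm{Pf}_k(z)=0
$$
is birational to a $K3$ surface whose second cohomology contains $A(2)$ as a Hodge sublattice with the period $W$.
\end{cor}

\begin{proof}
Let $S\subset X$ be the component of the fixed locus of $\iota$ through the point $x$ over $o$. For $X=K_2(J)$, it is the closure of the set of triples $\{0,u,-u\}$, that is, the Kummer surface of $J$. The divisor $2\delta$ restricts to $3e_0+e_1+\dots+e_{15}$, where the $e_\nu$ are the exceptional curves. So $(\delta|_S)^2=-12$, and the restriction $H^2(X,\Z)\to H^2(S,\Z)$ multiplies the form by $2$. By deformation, $S$ is a $K3$ surface with this property for general $W$. In particular $(L|_S)^2=4$.

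By Theorem \ref{Input} (1) and deformation, the fibre of $\varphi$ over $o$ is the reduced point $x$. Hence $\varphi$ maps $S$ birationally onto a quartic surface in $\PP^3$.

Decompose a vector as $w+z$, with $w$ even and $z$ odd. Then
$$
C(w+z)=3M(z)\,{}^t(w_{p_0},2w_{p_1},\dots,2w_{p_4})+C(w).
$$
So $(\mathrm{Pf}(z)\cdot\Theta(W))\,s=\mathrm{Pf}(z)\cdot C(w)$ on $X$. The right hand side vanishes to order at least $3$ along $S$, while $s$ has order $2$ at $x$. Therefore $\mathrm{Pf}(z)\cdot\Theta(W)$ vanishes on $S$. For general $W$ this quartic form is nonzero, so it is the equation of $\varphi(S)$.
\end{proof}

\begin{cor}\label{CorQ}
Let $K\subset\C$ be a field, and suppose that $a=c\,\Theta(W)\in K^5$ with $c\neq0$. Then $Y_a$ is defined over $K$. So is the unique $2$-form $\sigma_a$ which is regular on its smooth projective models and has the value $\varpi_a$ at $o$. The period vector of this $K$-rational form is
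$$
\pm(2\pi i)^2\,\frac{\Theta_k(W)}{a_k}\,Z(W)
$$
for any $k$ with $a_k\neq0$.
\end{cor}

\begin{proof}
The cubics $C_k$ and the point $o$ are defined over $\Q$, and $\varpi_a$ is defined over $K$. By uniqueness, $Y_a$ and $\sigma_a$ are invariant under $\mathrm{Aut}(\C/K)$. The formula follows from Theorem \ref{Main} (3) and $\sig_{}$\,$\sigma_a=c^{-1}\sigma_{\Theta(W)}$.
\end{proof}

This is the analogue for hyperk\"ahler fourfolds of Jacobi's formula, which expresses the period of an algebraic differential on an elliptic curve by a theta constant of weight one.

\end{document}
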